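\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\bA}{\overline{\mathcal{A}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fz}{\mathfrak{z}}
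\newcommand{\fd}{\mathfrak{d}}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Nil}{Nil}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}
\title[Reduction of Singularities of Foliations]{Reduction of Singularities of Foliations of Arbitrary Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Foliation, Resolution of singularities, Weighted blowing-up, Log-canonical}
\maketitle

\section*{Abstract}
Let $\theta$ be a singular foliation, of any rank, on a smooth complex algebraic variety of any dimension. We prove that a finite sequence of weighted blowings-up transforms $\theta$ into a locally free logarithmic foliation with log-canonical singularities. No first integrals are assumed. In particular, every foliated variety has a birational model with quotient singularities on which the foliation is log-canonical.

\section{Introduction}
This article is about reduction of singularities of foliations when neither the dimension nor the rank is restricted. Let $M$ be a smooth irreducible complex algebraic variety, $E$ a \emph{simple normal crossing} (SNC) divisor, possibly empty, and $\theta$ a \emph{foliation} of rank $r\geq1$ (i.e. a saturated coherent subsheaf of $\Der_M$ closed under the Lie bracket). We keep the letter $\theta$ for the foliation induced on any birational model.

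A germ of vector field is \emph{nilpotent} if it vanishes at the point and its linear part is nilpotent. We say that $\theta$ is \emph{elementary} at $p$, with respect to $E$, if $\theta\cap\Der_M(-\log E)$ is free at $p$ and no basis of its completion contains a nilpotent vector field. Regular points of $\theta$ outside $E$ are elementary. In rank one this is the classical notion, which is equivalent to being log-canonical \cite[Fact I.ii.4]{McP}. Belotto da Silva and Spicer \cite[Theorem 1.1]{BS} obtained the corresponding linear criterion for locally free foliations of higher rank.

\begin{problem}\label{prb:main}
To find a sequence of blowings-up after which $\theta$ is elementary at every point.
\end{problem}

\begin{remark}
Ordinary blowings-up do not suffice, already for vector fields in dimension three \cite[Section 1.4]{Pan}. One has to allow weighted blowings-up, and hence orbifolds.
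\end{remark}

Problem \ref{prb:main} was solved for surfaces by Seidenberg \cite{Sei}. For threefolds it was solved by Cano \cite{Can} in rank two, and by Panazzolo \cite{Pan} and McQuillan--Panazzolo \cite{McP} in rank one. In arbitrary dimension, Belotto da Silva \cite{Bel} showed how to principalize an ideal locally without spoiling a foliation whose singularities are already mild. Abramovich, Belotto da Silva, Temkin and W{\l}odarczyk \cite{ABTW} made this global using weighted blowings-up, and solved Problem \ref{prb:main} for Darboux totally integrable foliations. In \cite[Theorem 1.4]{BS} it is solved for pull-backs, under rational maps, of foliations which are either already reduced or defined in dimension at most three. See \cite{CS} for the role of the problem in birational geometry. We solve it in general:

\begin{theorem}[Main Theorem 1]\label{thm:main}
Let $(M,\theta,E)$ be as above. There exist a finite composition of weighted blowings-up $\sigma:\widetilde M\to M$, where $\widetilde M$ is a smooth orbifold, and an SNC divisor $\widetilde E$ containing $\sigma^{-1}(E)$ and the exceptional divisors, such that:
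\begin{itemize}
\item The foliation $\theta$ is elementary with respect to $\widetilde E$ at every point of $\widetilde M$. In particular, $\theta\cap\Der_{\widetilde M}(-\log\widetilde E)$ is locally free and log-canonical.
\item Every local section of $\theta\cap\Der_M(-\log E)$ lifts to a regular vector field on $\widetilde M$.
\item The morphism $\sigma$ is an isomorphism over the set of elementary points of $M\setminus E$.
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor:main}
Let $\theta$ be a foliation on a normal complex algebraic variety $X$. There is a projective birational morphism $X'\to X$ such that $X'$ has abelian quotient singularities and $\theta$ is log-canonical on $X'$.
\end{corollary}

\begin{remark}
A given ideal can be made monomial at the same time: principalize it first, and include its support in $E$. We do not claim that $\sigma$ is functorial, and we do not treat analytic foliations.
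\end{remark}

\subsection{Overview of the proof}
We first prove a statement about arbitrary sheaves of vector fields.

\begin{theorem}[Main Theorem 2]\label{thm:main2}
Let $\Lambda$ and $\cN\neq0$ be coherent sheaves of vector fields on an orbifold $M$, tangent to a divisor $E$. There exist a finite composition of weighted blowings-up $\sigma:M^*\to M$ and an effective divisor $D$, supported on the exceptional divisors, such that:
\begin{enumerate}
\item The sections of $\sigma^*\Lambda$ and of $\cN(D):=\sigma^*\cN\otimes\cO(D)$ are regular vector fields, tangent to $\sigma^{-1}(E)$ and to the exceptional divisors.
\item The centers lie over points at which all sections of $\cN$ are nilpotent.
\item Let $M''\to M^*$ be a birational morphism of orbifolds to which $\Lambda$ and $\cN(D)$ lift. At no geometric point of $M''$ is $\cN(D)$ contained in a Lie algebra of nilpotent formal vector fields normalized by $\Lambda$.
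\end{enumerate}
\end{theorem}

To prove it, we mark the sections of $\cN$ with $1$ and those of $\Lambda$ with $0$. We only blow up weighted centers on which each vector field has weight at least its mark. The main invariant is the least possible value $w$ of the largest weight of such a center. It is studied by giving the mark $-w$ to all vector fields. The difficulty is that this need not produce a hypersurface of maximal contact.

\begin{example}
Let $\xi=y\partial_x+x^2\partial_y$. It has weight $1$ when $x,y$ have weights $2,3$. The vector field
\[
[\xi,[\xi,[\xi,\partial_y]]]=2(y\partial_y-x\partial_x)
\]
has mark $3-w$ and is not nilpotent, which forces $w\geq3$. So $w=3$ is detected by an eigenvalue. For an ideal, it would be detected by a derivative which is a unit.
\end{example}

We show that $w$ is always detected in one of these two ways (Lemma \ref{lem:loop}). We then convert eigenvalues into units, by making approximate eigenfunctions monomial. In order to deduce Theorem \ref{thm:main}, we count at each point the independent non-nilpotent directions of $\theta$. We apply Theorem \ref{thm:main2} to a complement $\cN$ of these directions, cut out by traces along a formal center manifold, and we show that the count increases.

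Several tools are borrowed. Marks, maximal contact and coefficient ideals come from Hironaka's method (see \cite{Ko}). Weighted and cobordant blowings-up are used as in \cite{ATW,Wl,ABTW}, and invariant ideals are principalized as in \cite{Bel}. Lemma \ref{lem:priv} adapts the privileged coordinates of sub-Riemannian geometry \cite{Bell,LM}. The noetherian inductions at generic points are inspired by Temkin \cite{Tem}.

\section{Notation and background}
\subsection{Orbifolds and formal vector fields}\label{ssec:formal}
An \emph{orbifold} is a separated Deligne--Mumford stack with trivial generic stabilizer of the form $[Y/G]$, where $Y$ is smooth, irreducible and quasi-affine and $G$ is a torus. Smooth varieties are orbifolds: the complements of the members of a finite affine cover are divisors, and the fiber product of their $\mathbb G_m$-torsors is quasi-affine. We compute in \'etale charts. For a geometric point $p$ of $M$ with field $\kappa$, we denote by $R_p\cong\kappa[[x_1,\dots,x_m]]$ the completed local ring of $M_\kappa$ at $p$, and by $\fm$ its maximal ideal.

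A formal vector field $\gamma$ vanishing at $p$ has a semisimple part, equal to $\gamma_s=\sum\lambda_ix_i\partial_{x_i}$ in suitable coordinates. Let $P$ be an ideal, or a module of vector fields or of logarithmic forms, stable under the Lie derivative $\cL_\gamma$. By Jordan decomposition on jets and the Artin--Rees lemma, $P$ is stable under $\gamma_s$ and is minimally generated by eigenvectors of $\gamma_s$. Their eigenvalues are those of $\gamma$ on $P/\fm P$. In particular, a nilpotent vector field acts nilpotently on $P/\fm P$. The prime ideal
\[
I_\gamma=(x_i:\lambda_i\neq0)
\]
contains every eigenfunction of $\gamma_s$ with non-zero eigenvalue.

We say that $\gamma$ \emph{log-vanishes} at $p$ if $\gamma\in\fm\Der(-\log E)$. The equations of the components of $E$ can then be chosen among the $x_i$ with $\lambda_i=0$. An \emph{$E$-monomial} is a unit times a monomial in these equations. It does not belong to $I_\gamma$.

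\begin{lemma}\label{lem:eigen}
Suppose that $\gamma$ log-vanishes. Let $P\subset P'$ be free $\gamma$-stable modules as above, of equal rank, such that the determinant of the inclusion is an $E$-monomial. Then $\gamma$ has the same eigenvalues on $P/\fm P$ and $P'/\fm P'$. Modulo $I_\gamma$, the inclusion splits into one block for each eigenvalue, and the determinant of each block is an $E$-monomial.
\end{lemma}
\begin{proof}
Take bases of eigenvectors. Modulo $I_\gamma$, the matrix entries joining different eigenvalues vanish, while the determinant does not. So the blocks are square, and their determinants divide an $E$-monomial in the regular ring $R_p/I_\gamma$.
\end{proof}

\subsection{Weighted blowings-up}
A \emph{formal center} at $p$ is a valuation $v$ of $R_p$ which is monomial in some coordinates, with rational weights $w_i=v(x_i)\geq0$. We put $v(x^\beta\partial_{x_i})=\sum_j\beta_jw_j-w_i$, and extend this to vector fields by taking the minimum over their terms. So $v(\xi)\geq a$ if and only if $v(\xi f)\geq v(f)+a$ for all $f$. A vector field with $v(\xi)>0$ is nilpotent.

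A \emph{center} on a smooth variety $Y$ is a decreasing filtration $(F^a)_{a\in\mathbb Q}$ of $\cO_Y$ by ideals, with a smooth closed \emph{support}. Off the support, $F^a=\cO_Y$. Near a point of the support, $F^a$ is generated by the monomials of weight $\geq a$ in coordinates with rational weights $w_i\geq0$. We allow the support to be empty, or to contain a component of $Y$ (where all $w_i=0$). Choose $N\geq1$ such that all $Nw_i$ are integers. The \emph{cobordant blowing-up} \cite{Wl} is the open subset
\[
Y'\subset\Spec_Y\bigoplus_{j\in\mathbb Z}F^{j/N}s^{-j}
\]
where the terms with $j>0$ do not all vanish. It is smooth, with local coordinates $s$ and $x_is^{-Nw_i}$, and it is quasi-affine if $Y$ is. Off the support it equals $Y\times\mathbb G_m$, and over a component contained in the support it is empty. The grading defines an action of $\mathbb G_m$, whose generator $\mathcal E$ vanishes nowhere on $Y'$.

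If $M=[Y/G]$ and the center is $G$-invariant with support $\neq Y$, then $[Y'/G\times\mathbb G_m]\to M$ is a \emph{weighted blowing-up}. It is proper and birational, with exceptional divisor $(s=0)$. The integers $Nw_i$ need not be coprime.

\subsection{Invariant principalization}\label{ssec:princ}
We use Hironaka's theorem in its functorial form \cite{BM,Ko}. For a non-zero ideal $\mathcal J$ on an orbifold, there is a sequence of blowings-up with smooth centers over $V(\mathcal J)$ after which $\mathcal J$ is invertible with SNC support. By functoriality, every local vector field preserving $\mathcal J$ is tangent to the successive centers, and therefore lifts (cf. \cite[Lemma 7.1]{Bel}).

\section{Elementary singularities}
\begin{definition}
Let $\theta$ be a foliation on an orbifold $M$ with an SNC divisor $E$. A \emph{lattice} is a locally free involutive subsheaf $\Lambda\subset\theta\cap\Der_M(-\log E)$ which equals $\theta$ outside $E$. We call $(M,\Lambda,E)$ a \emph{foliated orbifold}. An element of $\widehat\Lambda_p=\Lambda\otimes R_p$ is \emph{primitive} if it is not in $\fm\widehat\Lambda_p$. The point $p$ is \emph{elementary} if no primitive element is nilpotent, and $\Nil(M)$ denotes the set of the other points.

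A \emph{modification} $\pi:(M',\Lambda',E')\to(M,\Lambda,E)$ is a composition of weighted blowings-up such that $E'$ contains $\pi^{-1}(E)$ and the exceptional divisors, and $\pi^*\Lambda\subset\Lambda'$.
\end{definition}

\subsection{Main invariants}\label{ssec:inv}
Consider the exact sequence
\[
0\to\ff_p\to\Lambda\otimes\kappa\to\Der_M(-\log E)\otimes\kappa\to Q_p\to0,
\]
and let $k(p)$ be the rank of the middle map. The space $\ff_p$ of log-vanishing elements modulo $\fm\widehat\Lambda_p$ is a Lie algebra, which acts by brackets on $\Lambda\otimes\kappa$ and on $Q_p$. Let $l(p)$ be the dimension of the set of characteristic polynomials of the elements of $\ff_p$ acting on $Q_p$. Our main invariant is the pair $(k,l)$, ordered lexicographically. It takes finitely many values.

Let $\fa_p$ be the largest proper $\widehat\Lambda_p$-invariant ideal of $R_p$, and put
\[
\Lambda_p^\circ=\widehat\Lambda_p\cap\fa_p\Der(-\log E).
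\]
This is a Lie ideal of $\widehat\Lambda_p$. Let $\alpha=(\alpha_1,\dots,\alpha_k)$, with $k=k(p)$, be logarithmic one-forms such that $\alpha:\widehat\Lambda_p\to R_p^k$ is onto. The $(k+1)$-minors of $\widehat\Lambda_p\to\Der(-\log E)$ generate a proper invariant ideal, so they lie in $\fa_p$. It follows that
\begin{equation}\label{eq:ker}
\ker\alpha\subset\Lambda_p^\circ .
\end{equation}
In particular $\Lambda_p^\circ$ maps onto $\ff_p$. An element $\gamma\in\Lambda_p^\circ$ sends $\Lambda\otimes\kappa$ into $\ff_p$. Hence it has the same non-zero eigenvalues on $Q_p^*$, on $\Omega^1(\log E)\otimes\kappa$ and on $\fm/\fm^2$. We call them the \emph{spectrum} of $\gamma$, or of its class in $\ff_p$.

\begin{lemma}\label{lem:elem}
\begin{enumerate}
\item The point $p$ is elementary if and only if every non-zero element of $\ff_p$ has non-empty spectrum. In this case $\ff_p$ is abelian.
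\item The set $\Nil(M)$ is closed.
\item The pair $(k,l)$ does not decrease under generization.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) A nilpotent element of $\widehat\Lambda_p$ log-vanishes and acts nilpotently on $Q_p$. Conversely, a class with empty spectrum lifts to a nilpotent element of $\Lambda_p^\circ$. A linear Lie algebra without non-zero nilpotent elements has no Levi factor, and is then abelian by Lie's theorem.

(2) Consider the points $(p,[\gamma])$ of the projectivized bundle of $\Lambda$ such that $\gamma\in\ff_p$ and $\gamma$ has the same non-zero eigenvalues, with multiplicities, on $\ff_p$ and on $Q_p$. Extend $\gamma$ with constant coefficients in a local basis. The second condition says that its positive powers have the same traces on the two middle terms of the exact sequence. So these points form a closed set. By (1), none lies over an elementary point. A nilpotent primitive element gives such a point, because it acts nilpotently on $\Lambda\otimes\kappa$. So the projection of this closed set is $\Nil(M)$.

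(3) The assertion is clear for $k$. Along a reduced subvariety on which $k$ is constant, the spaces $\ff_p$ and $Q_p$ form vector bundles, and $l(p)$ is the maximal rank of the differential of the characteristic polynomial along the fiber $\ff_p$. This is lower semi-continuous.
\end{proof}

\subsection{Behavior under blowings-up}
The next lemma gives a direct proof that elementary singularities are log-canonical (cf. \cite{BS}).

\begin{lemma}\label{lem:lc}
Suppose that $\Nil(M)=\emptyset$. Let $\pi:M'\to M$ be a morphism from a smooth orbifold, \'etale outside an SNC divisor $E'\supset\pi^{-1}(E)$. Then no primitive element of $\pi^*\Lambda\otimes R_q$ is a regular nilpotent vector field, for any point $q$ of $M'$, and
\begin{equation}\label{eq:lc}
\theta\cap\Der_{M'}(-\log E')\subset\pi^*\Lambda .
\end{equation}
\end{lemma}
\begin{proof}
Let $p=\pi(q)$, let $\delta_1,\dots,\delta_r$ be a basis of $\Lambda$, and suppose that $\delta=\sum a_i\delta_i$ is primitive, regular and nilpotent. Then $\sum a_i(q)\delta_i$ vanishes at $p$. It also log-vanishes, since for an equation $e$ of a component of $E$, the value of $\delta(e)/e$ at $q$ is the eigenvalue of $\delta$ on $eR_q/e\fm$. Lift its class to $\gamma\in\Lambda_p^\circ$.

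By Lemma \ref{lem:elem}(1), $I_\gamma\neq0$ and $\gamma$ acts nilpotently on $\Lambda\otimes\kappa$. So $\widehat\Lambda_p$ has a basis commuting with $\gamma_s$, and preserves $I_\gamma$. The non-zero ideal $J=I_\gamma R_q$ is therefore $\delta$-stable. On the quotient $J/\fm J$ of $I_\gamma/\fm I_\gamma$, the field $\delta$ acts as $\gamma$ does, that is, invertibly. This is a contradiction.

Since $\pi^*\Lambda$ is locally free, it is enough to check \eqref{eq:lc} at the generic point of a component $(t=0)$ of $E'$. If it failed, there would be a logarithmic field $\delta$ and $j\geq1$ such that $t^j\delta$ is primitive. But $t^j\delta$ is nilpotent at the points of $(t=0)$.
\end{proof}

It follows that $\Lambda=\theta\cap\Der_M(-\log E)$ at elementary points. Furthermore, in any modification, the points above elementary points are elementary.

For a formal vector field $\delta$, let $\fd(\delta)$ be the ideal generated by the coefficients $\delta(x_i)$ and by the traces of the positive powers of the Jacobian matrix of $\delta$. It does not depend on the coordinates, and it is proper if and only if $\delta$ is nilpotent.

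\begin{lemma}\label{lem:defect}
\begin{enumerate}
\item There is an integer $C$, depending only on $(M,\Lambda,E)$, such that $\fd(\delta)$ contains the $C$-th power of the ideal of $\Nil(M)$, for every $p$ and every primitive $\delta\in\widehat\Lambda_p$.
\item Let $\pi:M'\to M$ be a modification and $\pi(q)=p$. Suppose that the lift of $\delta\in\widehat\Lambda_p$ is $\mu\delta'$, where $\mu$ is an $E'$-monomial and $\delta'$ is logarithmic. Then $\fd(\delta)R_q\subset(\mu)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) On an affine chart, the generators of $\fd(\sum a_i\delta_i)$ are polynomials in the $a_i$ and their first derivatives, with regular coefficients. Regard these as independent variables. On each open set $(a_i\neq0)$, the common zeros of the polynomials lie over $\Nil(M)$. We conclude by the Nullstellensatz.

(2) The coefficients of $\delta$ are clearly divisible by $\mu$. Let $t$ be a variable occurring in $\mu$ with exponent $b\geq1$, and localize $R_q$ at $(t)$. There is a basis $\omega_i$ of $\Omega^1_{M'}(\log E')$ such that the $t^{a_i}\omega_i$ form a basis of $\pi^*\Omega^1_M$. By Cartan's formula, the matrix $B$ of $\cL_\delta$ in the basis $\omega_i$ is divisible by $t^b$, and so is $\delta(t)/t$. Hence the matrix of $\cL_\delta$ in the basis $t^{a_i}\omega_i$ is congruent modulo $t^b$ to a conjugate of $B$, and the traces of its powers are divisible by $t^b$. Modulo $t^b$ the operator $\cL_\delta$ is linear, so these traces do not depend on the basis of $\pi^*\Omega^1_M$. In the basis $dx_i$ its matrix is the Jacobian matrix.
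\end{proof}

\begin{lemma}\label{lem:lattice}
Let $\theta$ be a foliation on an orbifold $M^*$, and $E^*$ a proper closed subset outside which $\theta$ is locally free. There is a sequence of blowings-up over $E^*$ after which the preimage of $E^*$ is an SNC divisor, and the lifts of the sections of $\theta$ tangent to $E^*$ generate a lattice.
\end{lemma}
\begin{proof}
These sections form an involutive coherent sheaf $\Theta$. Their flows preserve $\Theta$, and hence its $r$-th Fitting ideal. Principalize the product of this ideal and the ideal of $E^*$ as in subsection \ref{ssec:princ}. The sections of $\Theta$ lift to logarithmic vector fields. They generate the pull-back of $\Theta$ modulo torsion, which is locally free because the Fitting ideal has become invertible \cite[Lemma 1]{Lip}.
\end{proof}

\section{Marked systems and admissible blowings-up}
Let $Y$ be a smooth quasi-affine variety, possibly disconnected. An \emph{operator} is a regular function or vector field on $Y$. We extend the Lie bracket by $[\xi,f]=\xi(f)$ and $[f,g]=0$. Marks belong to a group $\Gamma=\varepsilon\mathbb Z$, with $1/\varepsilon\in\mathbb N$, which may be enlarged when needed.

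\begin{definition}
A \emph{marked system} $\cA$ is a finite set of pairs $(\xi,a)$, where $\xi$ is an operator and $a\in\Gamma$. We freely add or remove any number of \emph{redundant} pairs: functions with mark $\leq0$, and pairs $(\xi,a)$ such that $\xi$ is locally an $\cO_Y$-linear combination of other members with marks $\geq a$.

A \emph{word} is an iterated bracket of members of $\cA$, marked with the sum of their marks. The \emph{closure} $\bA$ is the smallest sheaf of marked operators which contains $\cA$ and all $(f,0)$, and is stable under lowering marks, sums, products $(f\xi,a+b)$ and brackets $([\xi,\xi'],a+b)$.
\end{definition}

The functions and the vector fields of a given mark in $\bA$ form coherent sheaves, so they are generated by finitely many global sections.

\begin{definition}[Admissible blowing-up]
A formal center $v$ is \emph{admissible} if $v(\xi)\geq a$ for all $(\xi,a)\in\cA$. The \emph{cosupport} $V(\cA)$ is the set of closed points at which there is an admissible formal center. A center is admissible if it is so at each point of its support. For its cobordant blowing-up we require $N\Gamma\subset\mathbb Z$, and we define the \emph{transform}
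\[
\cA'=\{(s^{-Na}\xi,a):(\xi,a)\in\cA\}\cup\{(\mathcal E,0)\},
\]
where vector fields are extended by $\xi(s)=0$.
\end{definition}

These operators are regular on $Y'$. An admissible center is admissible for $\bA$, and the transform of a member of $\bA$ belongs to $\overline{\cA'}$.

For $w>0$, let $\cA^w$ be obtained by adding generators of $\Der_Y$ with mark $-w$. Its admissible centers are those of $\cA$ whose weights are all $\leq w$, so $V(\cA)=\bigcup_wV(\cA^w)$. We say that $\cA$ is \emph{$w$-framed} if $\cA=\cA^w$.

\begin{lemma}\label{lem:priv}
Suppose that the values at $p$ of the words span the tangent space, and that all words of positive mark vanish at $p$. Then
\[
v_p(f)=\min\{-(a_1+\dots+a_j):(\xi_1\cdots\xi_jf)(p)\neq0\},
\]
where $j\geq0$ and the $(\xi_i,a_i)$ are vector field words, is the largest admissible formal center at $p$. For $f\neq0$, the minimum is attained with $a_1\leq\dots\leq a_j\leq0$. The same holds for any set of formal operators with marks in $\Gamma$, over any field of characteristic zero.
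\end{lemma}
\begin{proof}
Let $\mathfrak L^a$ be the linear span of the vector field words of mark $\geq a$. Choose words $\eta_1,\dots,\eta_m$, of marks $-w_1\leq\dots\leq-w_m\leq0$, whose values form a basis adapted to the filtration $\mathfrak L^a(p)$. Write $\eta^\beta=\eta_1^{\beta_1}\cdots\eta_m^{\beta_m}$. The map
\begin{equation}\label{eq:priv}
f\longmapsto\sum_\beta(\eta^\beta f)(p)\,x^\beta/\beta!
\end{equation}
is a ring homomorphism with invertible linear part, so it defines formal coordinates.

We claim that, for $\xi_i\in\mathfrak L^{a_i}$, the functional $f\mapsto(\xi_1\cdots\xi_jf)(p)$ is a linear combination of the functionals $(\eta^\beta f)(p)$ with $\sum\beta_iw_i\leq-\sum a_i$. By induction on $j$ we may permute the factors, since commutators give shorter products with the same total mark. Each $\xi_i$ is a combination of those $\eta$'s which lie in $\mathfrak L^{a_i}$, plus an element of $\mathfrak L^{a_i}$ vanishing at $p$. The latter contributes zero once moved to the left. This proves the claim.

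So $v_p$ is the monomial valuation with $v_p(x_i)=w_i$. Its definition shows that $v_p(\xi)\geq a$ for the vector fields of $\cA$. If $(f,a)\in\cA$ is a function and $\sum a_i>-a$, then $\xi_1\cdots\xi_jf$ is a word of positive mark, so $v_p(f)\geq a$. Finally, if $v$ is admissible and $\xi_1\cdots\xi_jf$ is a unit, then $v(f)+\sum a_i\leq0$. Hence $v\leq v_p$.
\end{proof}

A \emph{contact pair} of mark $c>0$ at $p$ consists of a function $(x,c)$ and a vector field $(\eta,-c)$ of $\bA$ such that $\eta(x)(p)\neq0$. It remains a contact pair at nearby points and, after admissible blowings-up, at all points above them. For a $w$-framed system, Lemma \ref{lem:priv} gives:
\begin{itemize}
\item[(F1)] $V(\cA)$ is the zero set of the functions of positive mark in $\bA$. In particular it is closed.
\item[(F2)] If $p\in V(\cA)$, then $v_p(f)$ is at most $w$ times the multiplicity of $f$ at $p$.
\item[(F3)] If $(f,a)\in\bA$ and $v_p(f)=a>0$, there is a contact pair of mark $\leq a$ at $p$, namely $x=\xi_2\cdots\xi_jf$ and $\eta=\xi_1$.
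\end{itemize}

\begin{remark}\label{rk:product}
Pull $\cA$ back to an open subset of $Y\times\mathbb A^j$, and add the coordinate vector fields of $\mathbb A^j$ with mark $0$. By Lemma \ref{lem:priv}, the cosupport and, in the framed case, the valuations $v_p$ are pulled back from $Y$. This applies to a cobordant blowing-up off the support of its center. So $V(\cA')$ always lies over $V(\cA)$.
\end{remark}

We say that $\cA$ has \emph{dimension} $\leq n$ if, at each point of $V(\cA)$, its vector fields of mark $0$ span a subspace of codimension $\leq n$ of the tangent space. This property is kept when $\cA$ is enlarged. It is also kept under admissible blowings-up, because $\mathcal E$ is vertical and does not vanish.

\subsection{Coefficient systems}\label{ssec:coeff}
Suppose that $(x,c),(\eta,-c)\in\bA$, with $c\geq0$ and $\eta(x)=1$, and let $H=(x=0)$. The system $\cA_H$ consists of the restrictions to $H$ of
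\[
(\eta^jf,\ a-jc),\qquad(\eta^j(\xi x),\ a+c-jc),\qquad\bigl(\mathrm{ad}_\eta^j(\xi-\xi(x)\eta),\ a-jc\bigr),
\]
for $j\geq0$, functions $(f,a)\in\cA$ and vector fields $(\xi,a)\in\cA$. Assume that $\cA$ is $w$-framed. Then so is $\cA_H$. Its members of mark $<-w$ are redundant, so it is a marked system.

Every member of $\overline{\cA_H}$ is locally the restriction of a member of $\bA$ with the same mark, which kills $x$ if it is a vector field. By (F1), $V(\cA)\cap H\subset V(\cA_H)$.

In formal coordinates $(x,y)$ with $\eta=\partial_x$, the members of $\cA_H$ are the Taylor coefficients in $x$ of those of $\cA$, up to constant factors. So weights on $y$ are admissible for $\cA_H$ if and only if, together with the weight $c$ on $x$, they are admissible for $\cA$. In particular $V(\cA_H)=V(\cA)\cap H$.

\section{Main Theorem \ref{thm:main2}: Overview of the proof}
Theorem \ref{thm:main2} is a consequence of the following statement.

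\begin{theorem}\label{thm:system}
For every marked system $\cA$ there is a finite sequence of admissible cobordant blowings-up such that the final transform has empty cosupport.
\end{theorem}

We argue by induction on the dimension $n$ of the system. For $n=-1$ the cosupport is empty. In the three steps below, $\cA$ has dimension $\leq n$ and the theorem is assumed in dimension $\leq n-1$. Components can be treated one after the other, so we take $Y$ irreducible.

A \emph{move} replaces a $w$-framed system $\cA$ by $(\cA')^w$, where $\cA'$ is its transform by an admissible sequence. A succession of moves is a move, and a move for a larger system is a move for $\cA$. We call $\cA$ \emph{solvable} if some move makes its cosupport empty.

\medskip\noindent
{\bf Step 1.} Points with maximal contact (Section \ref{sec:contact}).

\begin{proposition}\label{prop:contact}
Let $\cA$ be $w$-framed. After a suitable move, the cosupport contains no point lying above a point where $\cA$ has a contact pair.
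\end{proposition}

\noindent
{\bf Step 2.} Creation of maximal contact (Section \ref{sec:tight}).

\medskip
We say that $\cA$ is \emph{slack} at $p$ if some admissible formal center at $p$ satisfies $v(\xi)>a$ for all $(\xi,a)\in\cA$ with $a>0$. At the other points of $V(\cA)$ it is \emph{tight}.

\begin{proposition}\label{prop:tight}
A $w$-framed system which is tight at every point of its cosupport is solvable.
\end{proposition}

\noindent
{\bf Step 3.} Termination (Section \ref{sec:width}).

\medskip
The \emph{width} $w(\cA)$ is the infimum of the largest weight of an admissible formal center, over all such centers at all points.

\begin{proposition}\label{prop:width}
If $V(\cA)\neq\emptyset$, the width is attained and is rational. The widths of the systems of dimension $\leq n$ with marks in a given finite set contain no infinite strictly increasing sequence.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:system}]
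If all members of positive mark are zero, we blow up $Y$ itself. Otherwise, as long as $V(\cA)\neq\emptyset$, the width $w=w(\cA)$ is positive. If $\cA^w$ were slack at some point, with center $v$, then $(1-t)v$ would be admissible for $\cA$ for small rational $t>0$, contradicting the definition of $w$. So $\cA^w$ is solvable by Proposition \ref{prop:tight}. The resulting transform $\cA'$ has empty cosupport or width $>w$, and its marks are those of $\cA$ together with $0$. By Proposition \ref{prop:width}, this can be repeated only finitely many times.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main2}]
Write $M=[Y/G]$. A local trivialization of the torsor $Y\to M$ gives horizontal lifts of vector fields. We mark with $0$ generators of the sheaf spanned by the vertical fields and the horizontal lifts of $\Lambda$. We mark with $1$ generators of the sheaf spanned by the horizontal lifts of $\cN$ and by the vertical fields multiplied by functions $\nu(f)$, where $\nu\in\cN$ and $f\in\cO_M$. Neither sheaf depends on the trivialization.

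Apply Theorem \ref{thm:system} to this system, obtaining $\cA^*$ on $Y^*$. At each step the vertical fields have mark $0$, so the center is invariant under the torus. Its support is a proper subset because $\cN\neq0$. We therefore get weighted blowings-up $M^*=[Y^*/G^*]\to M$. Let $D$ be defined by the product $\prod s_j^{N_j}$ over all the steps.

The regularity in (1) follows from that of $\cA^*$. The transforms of the original members kill the $s_j$. If $\xi$ has mark $a$ and $\xi(e)=he$, where $e$ is an equation of $E$, then $v(h)\geq a$ for each admissible $v$. So the transform of $\xi$ still preserves $(e)$. This proves (1). Assertion (2) holds because all centers lie over the initial cosupport, where the members of mark $1$ are nilpotent.

Suppose that (3) fails at $q$, for a Lie algebra $\fn$, and let $m=\dim M$. By Engel's theorem there are coordinates at $q$ such that $\fn(x_i)\subset(x_{i+1},\dots,x_m)+\fm^2$. For the weights $m+i$ on $x_i$, the elements of $\fn$ have weight $\geq1$ and all vector fields have weight $\geq-2m$. Mark $\fn$ with $1$, $\Lambda$ with $0$, and all formal vector fields with $-2m$. Since $\Lambda$ normalizes $\fn$, the Jacobi identity writes a word of positive mark as a sum of words of the same mark with no letter of mark $0$. So it vanishes at $q$. Lemma \ref{lem:priv} gives a formal center $v$ with $v(\Lambda)\geq0$ and $v(\fn)\geq1$.

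Trivialize the torsor $Y^*\to M^*$ over $R_q$, and extend $v$ to the ring $R_q[z^{\pm1}]$ of its total space by giving the torus coordinates $z_i$ weight $0$. The fiber coordinates of $Y\to M$ and the $s_j$ have the form $h_iz_i$, with $0\neq h_i\in R_q$. The lift of a vector field $\delta$ which kills them is
\[
\delta-\sum_i\frac{\delta(h_i)}{h_i}\,z_i\partial_{z_i},
\]
and it raises $v$ by at least $v(\delta)$. Hence every member of $\cA^*$ raises $v$ by at least its mark. The same holds for $(\cA^*)^w$ when $w$ is large, since the generators of $\Der_{Y^*}$ lift to meromorphic fields. So the functions of positive mark in the closure have $v>0$, and they vanish above $q$. By (F1), this contradicts $V(\cA^*)=\emptyset$.
\end{proof}

\section{Main Theorem \ref{thm:main2}: Maximal contact}\label{sec:contact}
In this section and the next, $\cA$ is $w$-framed.

\begin{lemma}\label{lem:uniform}
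Fix $c>0$. If $\cA$ has a contact pair of mark $c$ at every point of $V(\cA)$, then it is solvable.
\end{lemma}
\begin{proof}
\emph{Case I: there is a global pair with $\eta(x)=1$.} Then $V(\cA)\subset H=(x=0)$. At the points of $V(\cA)$ the fields of mark $0$ are tangent to $H$, so $\cA_H$ has dimension $\leq n-1$. Theorem \ref{thm:system} therefore applies to it.

An admissible center $F_H$ for $\cA_H$ defines a filtration
\[
F^a=\{f:(\eta^jf)|_H\in F_H^{a-jc}\text{ for all }j\geq0\}.
\]
This is a center on $Y$ with the same support. Its coordinates are $x$, of weight $c$, and sufficiently long truncations of $\sum_j(-x)^j\eta^j(y_i)/j!$, where the $y_i$ extend the coordinates of $F_H$. It is admissible by subsection \ref{ssec:coeff}.

Blow it up with the same integer $N$, and put $x'=s^{-Nc}x$ and $\eta'=s^{Nc}\eta$. Then $\eta'(x')=1$, and $H'=(x'=0)$ is the cobordant blowing-up of $H$. The defining formulas give $(\cA')_{H'}=(\cA_H)'$. Indeed, $s$ is a constant for the transforms of the old members, and the only non-redundant coefficient of $\mathcal E$ is the field $\mathcal E$ of $H'$. So the whole sequence for $\cA_H$ lifts. At the end, $V((\cA')^w)\subset V((\cA_H)')=\emptyset$.

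\medskip\noindent
\emph{Case II: the general case.} Choose global pairs $(x_i,\eta_i)$, $1\leq i\leq j$, of mark $c$, such that the union $Y_0$ of the sets $(\eta_i(x_i)\neq0)$ contains $V(\cA)$. On $Y_0\times\mathbb A^{2j}$ put $x=\sum t_ix_i$ and $\eta=\sum u_i\eta_i$. The open set $\widetilde Y=(\eta(x)\neq0)$ maps onto $Y_0$ with irreducible fibers. Consider on it the system of Remark \ref{rk:product}. Case I applies to the pair $(x,\eta/\eta(x))$.

Each of the resulting centers is stable under the $\partial_{t_i}$ and $\partial_{u_i}$, which have mark $0$. Since the fibers are connected, it is the pull-back of a center on the corresponding transform of $Y_0$, obtained by restriction to constant sections. That center is admissible. Its support lies over the closed set $V(\cA)\subset Y_0$, so it is a center on the transform of $Y$. Thus the sequence descends step by step, and it solves $\cA$.
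\end{proof}

\subsection{Lowering the order of auxiliary functions}\label{ssec:stages}
Let $(f_i,a_i)$ be finitely many marked functions, not all zero, with $a_i\geq0$. Their \emph{order} at $p\in V(\cA)$ is $\min_i(v_p(f_i)-a_i)\in\Gamma$. By (F2) it is bounded above. Suppose that it is everywhere $\leq d$, and put
\[
\cA_d=\cA\cup\{(f_i,a_i+d)\}.
\]
By the maximality of $v_p$, the set $V(\cA_d)$ is the locus where the order equals $d$. \emph{Stage $d$} consists in solving $\cA_d$, when this is possible. We then replace $\cA$ by its framed transform and the $f_i$ by their transforms as members of $\cA_d$, keeping the numbers $a_i$. Afterwards the order is everywhere $\leq d-\varepsilon$. Note that:
\begin{itemize}
\item[(S1)] If all $a_i+d>0$, then by (F3) the system $\cA_d$ has a contact pair of mark $\leq\max a_i+d$ at each point of its cosupport.
\item[(S2)] Over an open set on which the order is $<d$, all centers of stage $d$ are empty. There the stage only takes the product with a torus, and the order is unchanged.
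\end{itemize}

\subsection{Proof of Proposition \ref{prop:contact}}
For $c\in\Gamma$, $c>0$, let $U_c$ be the open set where there is a contact pair of mark $\leq c$. We prove the following two assertions, for all $w$-framed systems of dimension $\leq n$ with marks in $\Gamma$:
\begin{itemize}
\item[$(A_c)$] If $V(\cA)\subset U_c$, then $\cA$ is solvable.
\item[$(B_c)$] After a suitable move, the cosupport has no point above $U_c$.
\end{itemize}
Assertion $(A_\varepsilon)$ is Lemma \ref{lem:uniform}. Moreover, $(B_c)$ and Lemma \ref{lem:uniform} imply $(A_{c+\varepsilon})$, because contact pairs persist.

Let us show that $(A_c)$ implies $(B_c)$. We may assume $U_c\neq\emptyset$. Let the $(f_i,a_i)$ be generators of the ideals of functions of $\bA$ of marks $\varepsilon,2\varepsilon,\dots,c$. Their order is $0$ on $V(\cA)\cap U_c$. Run the stages $d$, from the maximal order down to $d=0$. Those with $d>0$ are trivial over $U_c$, by (S2). Stage $0$ can be performed by (S1) and $(A_c)$. Over $U_c$ the system $\cA_0$ has the same closure as $\cA$, so stage $0$ removes the cosupport of $\cA$ above $U_c$. Thus $(B_c)$ holds for $\cA$ \emph{provided the stages $d>0$ can be performed}.

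This proviso is met in the two cases we need. First, in deducing $(A_{c+\varepsilon})$, we use $(B_c)$ only for a system with $V(\cA)\subset U_{c+\varepsilon}$. For $d>0$ the cosupport of $\cA_d$ then lies above $U_{c+\varepsilon}\setminus U_c$, where there are pairs of mark exactly $c+\varepsilon$, and Lemma \ref{lem:uniform} applies. By induction, $(A_c)$ holds for every $c$. Second, once all the $(A_c)$ are known, (S1) shows that every stage can be performed, for any system. So $(B_c)$ holds in general.

By (F2), contact pairs at points of $V(\cA)$ have mark $\leq w$. The proposition is therefore $(B_w)$. \qed

\section{Main Theorem \ref{thm:main2}: Tight systems}\label{sec:tight}
\subsection{Loops}
A \emph{loop} is a vector field $L=\sum[\eta_i,\xi_i]$, where $(\eta_i,-c_i)$ and $(\xi_i,c_i)$ are vector fields of $\bA$ and $c_i>0$. It has mark $0$. The transform of a loop is a loop, and so is its bracket with a vector field of mark $0$. At $p\in V(\cA)$ we have $L(g)(p)=\sum\eta_i(\xi_ig)(p)$. Hence:
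\begin{equation}\label{eq:loop}
\text{if a loop does not vanish at $p\in V(\cA)$, there is a contact pair at $p$.}
\end{equation}

We need a graded version of Engel's theorem. The last step of its proof is Lazard elimination.

\begin{lemma}\label{lem:engel}
Let $\fp$ be a $\Gamma$-graded Lie algebra, with finite-dimensional pieces and degrees bounded below, generated by a finite-dimensional graded subspace $W$. Suppose that each element of $\fp_0$ acts nilpotently on each piece. Then there is $K$ such that every bracket of at least $K$ homogeneous elements of $W$, of total degree $\leq0$, is zero.
\end{lemma}
\begin{proof}
We use induction on $\dim\fp_{\leq0}$, the case $\fp_{\leq0}=0$ being trivial. The ideal $\fn$ generated by $\fp_{\leq0}$ is a finitely generated graded $\fp$-module, so it has a simple graded quotient $Q$. By Engel's theorem, the lowest piece of $Q$ contains a non-zero vector killed by $\fp_{\leq0}$. It generates $Q$, so by the Poincar\'e--Birkhoff--Witt theorem $\fp Q$ lies in higher degrees. Hence $\fp Q=0$.

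It follows that $[\fp,\fn]$ does not contain $\fp_{\leq0}$. On the other hand it contains $[\fp,\fp]_{\leq0}$, since a bracket of degree $\leq0$ has a factor of degree $\leq0$. So there is a homogeneous linear form $\chi$ on $\fp/[\fp,\fp]$ and a homogeneous $\eta\in W$ of degree $\leq0$ with $\chi(\eta)\neq0$.

Put $W'=\sum_i\mathrm{ad}_\eta^i(W\cap\ker\chi)$. This space is finite-dimensional, and is killed by some power $\mathrm{ad}_\eta^b$. It generates a subalgebra of $\ker\chi$, for which induction gives a constant $K'$. Consider a bracket of $t\geq2$ elements, $j$ of them in $W\cap\ker\chi$ and the others equal to $\eta$. By the Jacobi identity it is a combination of brackets of $j$ elements $\mathrm{ad}_\eta^{i}(y)$ of $W'$, with exponents adding up to $t-j$. So it vanishes unless $t\leq bj$, and we can take $K=\max(2,bK')$.
\end{proof}

\begin{lemma}\label{lem:loop}
If $\cA$ is tight at $p$, then there is a contact pair at $p$, or a loop defined near $p$ which is not nilpotent at $p$.
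\end{lemma}
\begin{proof}
We assume that there is neither, and prove that $\cA$ is slack at $p$, by induction on $\dim Y$.

Suppose that $v_p$ has a zero weight. Then a word of mark $0$ is a vector field which does not vanish at $p$. After shrinking $Y$ we can form a coefficient system $\cA_H$ with $c=0$ and $p\in H$. Contact pairs and non-nilpotent loops of $\cA_H$ would lift to $\cA$. So $\cA_H$ is slack at $p$, and therefore so is $\cA$.

Suppose now that all weights of $v_p$ are positive. They grade the polynomial operators in the coordinates of $v_p$, with finite-dimensional pieces. For $(\xi,a)\in\cA$, let $\bar\xi$ be the component of degree $a$ of $\xi$. We call it a \emph{positive letter} if $a>0$. Let $\fg$ be the graded Lie algebra generated by the $\bar\xi$, and put
\[
\mathfrak k=\sum_{c>0}[\fg_{-c},\fg_c].
\]
An element of $\mathfrak k$ is the sum of a constant and of the degree zero part of a loop. The constant is zero because there is no contact pair. So the elements of $\mathfrak k$ are nilpotent vector fields, and they act nilpotently on each piece of $\fg$.

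Let $W$ be the smallest space which contains the positive letters and is stable under brackets with the other letters. It is finite-dimensional, because its degrees are bounded. A word in the $\bar\xi$ with $j\geq1$ positive letters is a combination of brackets of $j$ elements of $W$. Let $\fp$ be the Lie algebra generated by $W$. It lies in the ideal $\mathfrak k\oplus\bigoplus_{c\neq0}\fg_c$, so $\fp_0\subset\mathfrak k$. Let $K$ be given by Lemma \ref{lem:engel}.

Now raise the marks of the positive letters by $\varepsilon/K$. Consider a word in the $\bar\xi$ whose new mark is positive. If its degree is positive, it vanishes at the origin. If its degree is zero, it lies in $\mathfrak k$ and vanishes at the origin. If its degree is negative, it has more than $K$ positive letters and is zero. The values of the words still span the tangent space, as the initial parts of the $\eta_i$ in Lemma \ref{lem:priv} show. That lemma therefore gives a center $v'$ with $v'(\bar\xi)\geq a$ for all $(\xi,a)\in\cA$, the inequality being strict when $a>0$.

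All words in the $\bar\xi$ are homogeneous, so the coordinates \eqref{eq:priv} of $v'$ are homogeneous. Hence $v_p$ and $v'$ are monomial in the same coordinates. Give these coordinates the weights $(1-t)v_p+tv'$, for a small rational $t>0$. The terms of $\bar\xi$ then have weight $\geq a$, and $>a$ if $a>0$. The terms of $\xi-\bar\xi$ still have weight $>a$, since by Dickson's lemma only finitely many of them need to be checked. So $\cA$ is slack at $p$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:tight}}
Let $\mathcal B$ be a system on $Y'$ obtained from $\cA$ by a move. Let $Z\subset V(\cA)$ be the closure of the image of $V(\mathcal B)$, and $\fz$ its ideal. By noetherian induction, it is enough to make $Z$ smaller by a further move when it is not empty. By Proposition \ref{prop:contact}, it is enough to find a move and an open set $U$ meeting $Z$ such that all points of the new cosupport above $U$ have contact pairs.

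This is immediate if $\cA$ has a contact pair at some point of $Z$. Otherwise, by Lemma \ref{lem:loop} and \eqref{eq:loop}, there are an affine open set $U$ meeting $Z$ and a loop $L$ on $U$ which vanishes, with non-nilpotent linear part, at each point of $Z\cap U$. Consider the decreasing sequence of ideals
\[
I_j=\bigl(L^j(g):g\in\cO(U)\bigr).
\]
At each point of $Z\cap U$, each $I_j$ contains a function with non-zero differential. We make three choices, in the following order.

\emph{Choice of $d_0$.} There is a monomial $\mu_0$ in the variables $s$ such that $\mu_0\partial$ is regular on $Y'$ for every vector field $\partial$ of $Y$, because $\cA$ is framed. If $q\in V(\mathcal B)$ and $\partial(f)$ is a unit at the image of $q$, then $v_q(f)\leq w+v_q(\mu_0)$. By (F2) there is a positive $d_0\in\Gamma$, \emph{independent of $j$}, such that $v_q(I_j)\leq d_0$ for all $q\in V(\mathcal B)$ above $U$.

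\emph{Choice of $e$.} By (F1) and the Nullstellensatz, there is $e$ such that the elements of $\fz^e$ belong to $\overline{\mathcal B}$ with mark $d_0$.

\emph{Choice of $j$.} At a generic point of $Z\cap U$ the ring $\cO/\fz^e$ is artinian. After shrinking $U$ around that point, there is $j$ such that
\begin{equation}\label{eq:stable}
I_j\subset I_{j+1}+\fz^e .
\end{equation}

Let $f_i$ be global functions which generate $I_j$ on $U$. Apply subsection \ref{ssec:stages} to $\mathcal B$ and the $(f_i,0)$, performing all stages $d>0$. This is possible by (S1) and Proposition \ref{prop:contact}. We obtain a system $\mathcal B'$ and functions $f_i'=f_i/\mu$ of order $0$, where $\mu$ is a monomial in the new variables $s$.

Over $U$, the elements of $\fz^e/\mu$ belong to $\overline{\mathcal B'}$ with mark $d_0$. Indeed, the stages $d>d_0$ only contribute units there, by (S2). In a stage $d\leq d_0$, if $g$ has mark $d_0$, then $s^{-Nd}g$ is a multiple of its transform $s^{-Nd_0}g$.

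Let $q\in V(\mathcal B')$ lie above $U$. The transform of $L$ kills $\mu$, and $I_{j+1}$ is generated by $L(I_j)$. Dividing \eqref{eq:stable} by $\mu$, we find that the $f_i'$ lie in the ideal generated by $\fz^e/\mu$ and by functions of the form $L(g)$. Since some $f_i'$ has $v_q(f_i')=0$, there is $g$ with $v_q(Lg)=0$. By Lemma \ref{lem:priv}, $(\xi_1\cdots\xi_tLg)(q)\neq0$ for some words $\xi_i$ of mark $0$. Moving $L$ to the left, we see that $L$, or an iterated bracket of $L$ with some of the $\xi_i$, does not vanish at $q$. It is a loop, so there is a contact pair at $q$ by \eqref{eq:loop}. \qed

\section{Main Theorem \ref{thm:main2}: The width}\label{sec:width}
We prove Proposition \ref{prop:width}. In fixed formal coordinates, the real weight vectors which satisfy the admissibility inequalities form a rational polyhedron, by Dickson's lemma. If it is not empty, the largest weight attains its minimum on it at a rational point.

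Let $w=w(\cA)$. The closed sets $V(\cA^u)$, for rational $u>w$, are nested and non-empty, so they have a common point $p$. Take admissible centers at $p$ whose weight vectors converge to a vector $\mathbf w$ with largest entry $w$. A coordinate system is admissible for $\mathbf w$ if the coefficients of all terms of too small weight vanish. These are countably many polynomial equations in the coefficients of the change of coordinates and the inverse of its Jacobian at $p$. Any finite number of them are satisfied by a center of our sequence. Since $\mathbb C$ is uncountable, the Nullstellensatz holds in countably many variables, and the equations have a common solution. By the first paragraph, $w$ is attained and is rational.

Now choose, for each system, a center attaining its width. The fields of mark $0$ are tangent to its support, so at most $n$ weights are positive. Write the coordinates as $(x_1,\dots,x_{n'},z)$, where $n'\leq n$ and the $z$ have weight zero. For each mark $a$ and $1\leq i\leq n'$, let $\mathfrak b_{a,i}\subset\mathbb C[x]$ be generated by the $x^\beta$ such that a term $x^\beta z^{\beta'}\partial_{x_i}$ occurs in a member of mark $a$. Define $\mathfrak b_{a,0}$ in the same way from the terms $x^\beta z^{\beta'}$ and $x^\beta z^{\beta'}\partial_{z_j}$. With $w_0=0$, the width is the minimum of $\max w_i$ subject to $w_i\geq0$ and
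\[
\textstyle\sum_j\beta_jw_j\geq a+w_i\qquad\text{for all }x^\beta\in\mathfrak b_{a,i}.
\]
By Maclagan's theorem \cite{Mac}, there is no infinite antichain of monomial ideals in $\mathbb C[x]$. There is no infinite strictly increasing chain either. So any infinite sequence of systems has a subsequence along which $n'$ is constant and each of the finitely many ideals $\mathfrak b_{a,i}$ weakly decreases. Along this subsequence the width does not increase. \qed

\section{Main Theorem \ref{thm:main}: Raising the invariant}
Let $U_0$ be the open set of elementary points outside $E$ in the variety of Theorem \ref{thm:main}. Lemma \ref{lem:lattice}, applied to the union of $E$ and the locus where $\theta$ is not free, gives a foliated orbifold. All sections of $\theta\cap\Der(-\log E)$ lift to it, because their flows preserve that union. From now on, foliated orbifolds contain $U_0$ in the complement of their divisor, and modifications are isomorphisms over $U_0$.

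\begin{proposition}\label{prop:raise}
Let $\pi:(M',\Lambda',E')\to(M,\Lambda,E)$ be a modification, $Z$ an irreducible component of $\pi(\Nil(M'))$, and $p$ the geometric generic point of $Z$. There is a modification $M''\to M'$ such that $(k,l)(q)>(k,l)(p)$ for every point $q$ of $M''$ above $p$.
\end{proposition}

Here $\kappa$ is an algebraic closure of the residue field of $Z$, and points above $p$ are $\kappa$-points.

\begin{proof}[Proof of Theorem \ref{thm:main}]
We prove the following by descending induction on $\iota$: every foliated orbifold $M$ has a modification $\pi:M'\to M$ such that the closed set $\pi(\Nil(M'))$ contains no point with $(k,l)\geq\iota$. This is trivial if $\iota$ exceeds all possible values.

Take $\pi$ with $\pi(\Nil(M'))$ minimal. Suppose that it contains a point with $(k,l)\geq\iota$. By Lemma \ref{lem:elem}(3), we can take this point to be the generic point $p$ of a component. Apply Proposition \ref{prop:raise}, and then the induction hypothesis to $M''$. All points above $p$ become elementary, and by Lemma \ref{lem:lc} the points above elementary points remain elementary. This contradicts the minimality.

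For $\iota=(0,0)$ we obtain $\Nil(M')=\emptyset$. By Lemma \ref{lem:lc}, the final lattice is $\theta\cap\Der(-\log\widetilde E)$. The dual of its determinant is $K_\theta+\Delta$, where $\Delta$ is the sum of the non-invariant components of $\widetilde E$. Taking determinants in \eqref{eq:lc}, we see that the discrepancies of $(\theta,\Delta)$ are $\geq0$ on invariant divisors and $\geq-1$ on the others. This is the definition of log-canonical.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Resolve the singularities of $X$, apply Theorem \ref{thm:main}, and let $X'$ be the coarse space of $\widetilde M$. It is projective over $X$, and locally the quotient of a smooth chart by a finite subgroup of a torus. The quotient of a log-canonical foliation on a smooth variety by a finite group is log-canonical \cite[Lemma 2.2(2)]{BS}.
\end{proof}

The rest of the section proves Proposition \ref{prop:raise}. We write $(k,l)=(k,l)(p)$.

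\subsection{The formal center manifold}
Let $\fz$ be the ideal of $Z$. It is $\Lambda$-invariant, because the flows of $\Lambda$ lift to $M'$ and preserve $\Nil(M')$. Let $C$ be the constant of Lemma \ref{lem:defect} for $M'$. Near the fiber over $p$ we have $\Nil(M')\subset\pi^{-1}(Z)$, and therefore
\begin{equation}\label{eq:C}
\fz^C\subset\fd(\delta)\quad\text{for all $q\in M'$ above $p$ and all primitive $\delta\in\widehat{\Lambda}'_q$.}
\end{equation}

Let $A$ be the completed strict henselization of $M$ at the generic point of $Z$. Its maximal ideal is $\fz A$ and its residue field is $\kappa$. Vector fields act on $A$ by continuity. We denote base change to $A$ by a subscript. For $q\in M'$ above $p$, the morphism $\Spec R_q\to M'_A$ is flat.

We pass from $M'_A$ to $M'$ as follows. Let $\mathcal P$ be a coherent sheaf on $M'$, let $\cK\subset\mathcal P_A$ be a coherent subsheaf, and let $j\geq1$. The scheme $\Spec A/\fz^j$ is a profinite Galois cover of the corresponding infinitesimal neighborhood of the generic point of $Z$. By Galois descent there is a coherent sheaf $\cK^{(j)}$ on $M'$ such that
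\begin{equation}\label{eq:descent}
\fz^j\mathcal P\subset\cK^{(j)}\subset\mathcal P,\qquad\cK^{(j)}_A=\fz^j\mathcal P_A+\sum_gg\cK,
\end{equation}
where $g$ runs over the Galois group. Our sheaves $\cK$ will depend on some choices, and $g\cK$ is the sheaf given by the conjugate choices.

Choose closed logarithmic forms $\alpha=(\alpha_1,\dots,\alpha_k)$, among the $dx_i$ and $dx_i/x_i$ of a chart, such that $\alpha:\Lambda_A\to A^k$ is onto. Its kernel $\mathfrak h$ is a Lie algebra of log-vanishing vector fields, and $\mathfrak h/\fz\mathfrak h=\ff_p$. Fix $\gamma\in\mathfrak h$, to be specified later, and put
\[
I=\bigcap_jI_j,\qquad I_j=A\cdot\gamma^j(A).
\]
By Chevalley's lemma, for each $b$ we have $I_j\subset I+\fz^bA$ when $j$ is large. So $\gamma$ acts topologically nilpotently on $A/I$. Moreover $I\subset I_{j+1}\subset A\gamma(I)+\fz^bA$ for all $b$, so $I=A\gamma(I)$. Hence $\gamma$ acts invertibly on $I/\fz I$.

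Let $q$ be a point above $p$ in any modification $(M_1,\Lambda_1,E_1)$ of $M$, and write $\widehat\Lambda_q=\Lambda_1\otimes R_q$. The forms $\alpha_i$ remain logarithmic, and $\alpha:\widehat\Lambda_q\to R_q^k$ is onto. So $k(q)\geq k$. We call $q$ \emph{persistent} if $k(q)=k$. Its image in any intermediate modification is then persistent too. At a persistent point, $\mathfrak h\subset\Lambda_q^\circ$ by \eqref{eq:ker}. We write $I_q\subset R_q$ for the ideal $I_\gamma$ of subsection \ref{ssec:formal}.

\begin{lemma}\label{lem:persist}
Let $q$ be persistent.
\begin{enumerate}
\item Each element of $\mathfrak h$ has the same spectrum at $p$ and $q$, and the same eigenvalues on the fibers of $\Lambda$ at $p$ and of $\Lambda_1$ at $q$. In particular $l(q)\geq l$.
\item The ideal $I_q$ is the saturation of $IR_q$ with respect to the equation of $E_1$.
\item We have $I_q+\fz R_q\subset\fa_q$.
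\end{enumerate}
\end{lemma}
\begin{proof}
(1) The pull-backs of $\Omega^1_M(\log E)$ and $\Lambda$ are contained in $\Omega^1_{M_1}(\log E_1)$ and $\Lambda_1$, with equality outside $E_1$. Apply Lemma \ref{lem:eigen}.

(2) Since $\gamma$ is invertible on $IR_q/\fm IR_q$, we have $IR_q\subset I_q$. For $f\in A$, the functions $\gamma^j(f)$ tend to zero modulo $IR_q$, so $\gamma_s(f)\in IR_q$. Apply this to coordinates of $M$. By Cramer's rule, the Jacobian determinant of $M_1\to M$ multiplies $\gamma_s(R_q)$, and hence $I_q$, into $IR_q$. This determinant is an $E_1$-monomial, and the prime ideal $I_q$ contains no $E_1$-monomial.

(3) The ideal $I_q$ is generated by $\gamma(I_q)\subset\fa_q$. The module $\widehat\Lambda_q$ is generated by $\Lambda$ and by $\ker\alpha\subset\Lambda_q^\circ$. So the proper ideal $\fa_q+\fz R_q$ is invariant, and it equals $\fa_q$.
\end{proof}

Let $\mathcal W$ be the saturation of $I\cO_{M'_A}$ with respect to $E'$. By (2), it generates $I_q$ at each persistent point of $M'$. Also by (2), if a persistent point $q''$ lies above $q'$, then $I_{q'}R_{q''}\subset I_{q''}$.

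\subsection{Case 1: the Lie algebra $\ff_p$ is not nilpotent}
By Engel's theorem, we can choose $\gamma$ with a non-zero eigenvalue $\lambda$ on $\ff_p$. Let $\mathcal J$ be the smallest $\Lambda'$-invariant ideal containing the ideal $\mathcal W^{(C)}$ of \eqref{eq:descent}. Its zero set lies over $Z$.

Let $q'\in M'$ be persistent, and let $J$ be the smallest invariant ideal of $R_{q'}$ containing $I_{q'}$. We claim that $\fz^C\subset J$. By Lemma \ref{lem:persist}(1), there is a primitive $\delta$ with $[\gamma_s,\delta]=\lambda\delta$. Take coordinates with $\gamma_s(x_i)=\lambda_ix_i$. If $\lambda_i\neq0$, then $x_i\in I_{q'}$ and $\delta(x_i)\in J$. The other coefficients of $\delta$, and the traces of the powers of its Jacobian matrix, are eigenfunctions whose eigenvalues are positive multiples of $\lambda$. They lie in $I_{q'}$. So $\fd(\delta)\subset J$, and the claim follows from \eqref{eq:C}. Thus $\mathcal JR_{q'}$ is the smallest invariant ideal which contains the ideals $I_{q'}$ given by all conjugate choices.

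Principalize $\mathcal J$ as in subsection \ref{ssec:princ}, and apply Lemma \ref{lem:lattice} to the preimage of $E'\cup V(\mathcal J)$. We obtain a modification $M''\to M'$. Suppose that $q''\in M''$ is persistent, with image $q'$. We have $\mathcal JR_{q''}=(\mu)$ for an $E''$-monomial $\mu$. For each conjugate choice,
\[
I_{q'}R_{q''}\subset(\mu)\cap I_{q''}=\mu I_{q''}\subset\mu\fa_{q''}.
\]
The ideal $\mu\fa_{q''}$ is invariant, so it contains $\mathcal JR_{q''}=(\mu)$, which is absurd. Hence $k(q'')>k$ at every point above $p$.

\subsection{Case 2: the Lie algebra $\ff_p$ is nilpotent}
The algebra $\ff_p=\mathfrak h/\fz\mathfrak h$ acts on $\Omega^1(\log E)\otimes\kappa$, which splits into generalized weight spaces. The weights are linear forms on $\ff_p$, and they span a space of dimension $l$. Since $p$ is not elementary, Lemma \ref{lem:elem}(1) gives $l<\dim\ff_p$, that is,
\begin{equation}\label{eq:room}
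k+l<r .
\end{equation}
Choose independent weights $\chi_1,\dots,\chi_l$, with multiplicities $d_1,\dots,d_l$. Choose $\gamma$ such that distinct weights take distinct values on it, and non-zero weights take non-zero values. Put $\lambda_j=\chi_j(\gamma)$. Note that $\gamma$ acts nilpotently on $\Lambda\otimes\kappa$, since it sends this space into $\ff_p$.

\medskip\noindent
\emph{Splitting along the center manifold.} Let $P=\Omega^1(\log E)\otimes A/I$. We claim that the generalized $\lambda_j$-eigenspace of $P\otimes\kappa$ lifts to an $\cL_\gamma$-stable direct summand $P_j$ of $P$. The argument is that of the classical splitting lemma for differential modules. Let $P=P'\oplus P''$ lift the decomposition into this eigenspace and the others. Suppose that the component $P'\to P''$ of $\cL_\gamma$, which is linear, vanishes modulo $\fz^b$. Replacing $P'$ by the graph of $\varphi:P'\to\fz^bP''$ changes this component by $[\cL_\gamma,\varphi]$ modulo $\fz^{b+1}$. The operator $\varphi\mapsto[\cL_\gamma,\varphi]$ is invertible on $\mathrm{Hom}(P',\fz^bP''/\fz^{b+1}P'')$, because $\gamma$ is topologically nilpotent on $A/I$ and the two summands have no common eigenvalue. So the component can be removed order by order.

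Let $\omega_j$ be a logarithmic $d_j$-form over $A$ which lifts a generator of $\det P_j$.

\medskip\noindent
\emph{Traces.} Let $q$ be a persistent point of a modification $M_1$, and let $u_1,\dots,u_{d_j}$ be the coordinates at $q$ on which $\gamma_s$ has eigenvalue $\lambda_j$. The module $P_j\otimes R_q/I_q$ is the $\lambda_j$-eigenmodule of $\gamma_s$ in $P\otimes R_q/I_q$. So Lemma \ref{lem:eigen} gives an $E_1$-monomial $g_j$ such that
\[
\omega_j\equiv g_j\,du_1\wedge\dots\wedge du_{d_j}\pmod{I_q}.
\]
By Lemma \ref{lem:persist}(1), $\widehat\Lambda_q$ has a basis commuting with $\gamma_s$. Hence every $\delta\in\widehat\Lambda_q$ preserves $I_q$, and $\delta(u)\equiv B_\delta u$ modulo $I_q^2$ for some matrix $B_\delta$. Modulo $I_q$, we get
\[
i_\delta\omega_j\equiv0,\qquad\cL_\delta\omega_j\equiv\tau_j(\delta)\,\omega_j,\qquad\text{where }\tau_j(\delta)=\mathrm{tr}\,B_\delta+\delta(g_j)/g_j .
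\]
The maps $\tau_j:\widehat\Lambda_q\to R_q/I_q$ are $R_q$-linear, and they have the following properties.
\begin{itemize}
\item[(T1)] $\tau_j([\delta,\delta'])=\delta\tau_j(\delta')-\delta'\tau_j(\delta)$.
\item[(T2)] For $\delta\in\Lambda_q^\circ$, the value $\tau_j(\delta)(q)$ is the trace of the linear part of $\delta$ on an invariant subspace.
\item[(T3)] For $\delta\in\mathfrak h$, we have $\tau_j(\delta)(q)=d_j\chi_j(\delta)$.
\end{itemize}
The first two follow from the formulas. For the third, note that $\bigwedge^{d_j}P\otimes R_q/I_q$ injects into $\Omega^{d_j}(\log E_1)\otimes R_q/I_q$. So the relation $\cL_\delta\omega_j=\tau_j(\delta)\omega_j$ holds in the former module, and we reduce it modulo $\fm$.

By (T3), the map $(\alpha,\tau):\widehat\Lambda_q\to R_q^k\oplus(R_q/I_q)^l$ is onto. By \eqref{eq:room}, its kernel contains a primitive element.

\begin{lemma}\label{lem:nil}
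Suppose that $(k,l)(q)=(k,l)$. Then
\[
\fn_q=\{\delta\in\Lambda_q^\circ:\tau_j(\delta)\in\fa_q/I_q\text{ for all }j\}
\]
is a submodule and a Lie ideal of $\widehat\Lambda_q$. It contains $\ker(\alpha,\tau)$ and $\fa_q\widehat\Lambda_q$, and all its elements are nilpotent.
\end{lemma}
\begin{proof}
All but the last assertion follow from (T1) and \eqref{eq:ker}. Suppose that $\nu\in\fn_q$ is not nilpotent. Choose $\gamma_1,\dots,\gamma_l\in\mathfrak h$ dual to $\chi_1,\dots,\chi_l$. If a constant combination $b_0\nu+\sum b_j\gamma_j$ is nilpotent, then $b_1=\dots=b_l=0$ by (T2) and (T3), and so $b_0=0$ as well. The coefficients of the characteristic polynomial are therefore homogeneous polynomials on $\kappa^{l+1}$ whose only common zero is the origin. They define a finite map, so $l(q)\geq l+1$. This is a contradiction.
\end{proof}

\noindent
\emph{End of the proof.} Let $\cK\subset\Lambda'_A$ be the sheaf of sections $\delta$ such that $\alpha(\delta)=0$ and such that all $i_\delta\omega_j$ and $\cL_\delta\omega_j$ vanish modulo $\mathcal W$. Since $\cL_{f\delta}\omega=f\cL_\delta\omega+df\wedge i_\delta\omega$, this is a coherent submodule. By flatness, it generates $\ker(\alpha,\tau)$ at each persistent point of $M'$.

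Put $\cN=\cK^{(C+1)}\subset\Lambda'$, as in \eqref{eq:descent}, and apply Theorem \ref{thm:main2} to $\Lambda'$ and $\cN$. Since $\cN=\Lambda'$ outside $\pi^{-1}(Z)$, the centers lie over $\pi^{-1}(Z)\cup\Nil(M')$ and avoid $U_0$. Then apply Lemma \ref{lem:lattice} to the union of the preimage of $E'$ and the exceptional divisors. We obtain a modification $(M'',\Lambda'',E'')$ of $M'$ with $\cN(D)\subset\Lambda''$.

Suppose that the conclusion of Proposition \ref{prop:raise} fails at a point $q''$. By Lemma \ref{lem:persist}(1), $(k,l)(q'')=(k,l)$. Let $q'$ be the image of $q''$ in $M'$, and let $\mu$ be an equation of $D$ at $q''$. It is an $E''$-monomial.

If $\delta\in\cK R_{q'}$, then $\delta/\mu\in\widehat\Lambda_{q''}$ and $\alpha(\delta/\mu)=0$. Furthermore, $\cL_\delta\omega_j$ vanishes modulo $I_{q'}$, hence modulo $I_{q''}$. So $\mu\,\tau_j(\delta/\mu)=0$ in the domain $R_{q''}/I_{q''}$, where $\mu\neq0$. This shows that
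\[
\mu^{-1}\cK\subset\fn_{q''}.
\]
Now take $\delta\in\cK R_{q'}$ primitive. By \eqref{eq:C} and Lemma \ref{lem:defect}(2), $\fz^CR_{q''}\subset(\mu)$. Using Lemma \ref{lem:persist}(3), we get
\[
\mu^{-1}\fz^{C+1}\Lambda'\subset\fa_{q''}\widehat\Lambda_{q''}\subset\fn_{q''}.
\]
The same arguments apply to each conjugate choice. By \eqref{eq:descent}, $\cN(D)$ is contained at $q''$ in the sum $\fn$ of the corresponding Lie ideals $\fn_{q''}$. By Lemma \ref{lem:nil} and Engel's theorem, each of these acts by zero on the simple subquotients of the $\Lambda^\circ_{q''}$-module $\fm/\fm^2$. So $\fn$ consists of nilpotent vector fields, and it is normalized by $\Lambda'$. This contradicts Theorem \ref{thm:main2}(3), and Proposition \ref{prop:raise} is proved. \qed

\end{document}
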